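# Lagrangian slice knots need not be decomposably slice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Legendrian knot that bounds an embedded Lagrangian disk but has no orientable decomposable filling. This disproves the Lagrangian slice–ribbon conjecture. The knot does not become decomposably slice after connected sum with any Legendrian knot. The obstruction is a new numerical invariant, defined from graded two-dimensional representations of the Chekanov–Eliashberg algebra. It is monotone under graded decomposable cobordisms, but not under Lagrangian concordances.

## 1. Introduction

We work in $(\mathbb R^3,dz-y\,dx)$ and its symplectization. An exact Lagrangian cobordism is *decomposable* if it is built from Legendrian isotopies, births of standard unknots, and saddles [EHK]. Read from top to bottom, a saddle pinches two adjacent strands of a front into two facing cusps.

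For Legendrian knots there are implications [CET]
$$\text{decomposably slice}\ \Longrightarrow\ \text{regularly slice}\ \Longrightarrow\ \text{Lagrangian slice}.$$
The *Lagrangian slice–ribbon conjecture* asserts that both can be reversed; see [Br, BZ, BRW].

### Previous results

* Breen [Br] proved that a regularly slice knot is decomposably concordant from the unknot after one stabilization of both knots. He posed the problems of showing that regularly slice knots are decomposably slice, and that regularly fillable links are decomposably fillable.
* Breen, Roy and Wang [BRW] reversed the second implication: every Lagrangian disk is regular, up to Weinstein deformation equivalence.
* Non-decomposable cobordisms with *nonempty negative end* are known. They include Lin's caps [Li], the non-regular concordances of Dimitroglou Rizell and Golovko [DG], and the examples in [X1, X2].
* Casals [Ca] found the first regular concordance that is not decomposable. It runs from the trefoil to the Whitehead double of $m(9_{46})$, and his result proves a conjecture of Cornwell, Ng and Sivek [CNS]. He expects that this double and the 2-copy of $m(9_{46})$ have some non-decomposable fillings, and refers to forthcoming work of Hughes, Ma, Ng and Pan. As he notes, both Legendrians also have decomposable fillings.

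To my knowledge, no non-decomposable Lagrangian disk was known, and no fillable Legendrian was known to lack a decomposable filling.

### New results

Section 6 defines explicit Legendrian knots $\Lambda_1,\Lambda_2,\dots$. The front of $\Lambda_1$ has 96 crossings.

**Theorem A.** *The knot $\Lambda_1$ bounds an embedded exact Lagrangian disk, but it has no orientable decomposable filling. Moreover, $\Lambda_1\#\Lambda$ is not decomposably slice for any Legendrian knot $\Lambda$.*

By [BRW], $\Lambda_1$ is regularly slice. So the first implication above cannot be reversed, and the stabilization in Breen's theorem is necessary. Both of his problems have negative answers for oriented fillings.

The phenomenon is general. Write $\operatorname{Aug}(\Lambda)$ for the finite set of homotopy classes of $\mathbb Z$-graded augmentations to $\mathbb F=\mathbb Z/2$.

**Theorem B.** *Let $\Lambda$ be any Legendrian knot of rotation number zero, and let $n\ge1$. There is an exact Lagrangian concordance from $\Lambda$ to $\Lambda_n\#\Lambda$. However, if there is a decomposable cobordism of Maslov class zero from a possibly empty link $\Lambda_-$ to $\Lambda_n\#\Lambda$, then, for the induced grading,*
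$$\operatorname{Aug}(\Lambda_-)=\emptyset\qquad\text{or}\qquad|\operatorname{Aug}(\Lambda_-)|\ge16^n .$$

**Corollary C.**

1. *For every $g\ge0$, some Legendrian knot has an exact filling of genus $g$ and Maslov class zero, but no decomposable filling of Maslov class zero.*
2. *For every Legendrian knot $\Lambda$ with a $\mathbb Z$-graded augmentation, there is a knot $\Lambda'$ admitting a Lagrangian concordance from $\Lambda$, but no decomposable one.*

As in [Br, BRW], these statements concern Legendrian isotopy classes. I do not decide whether another Legendrian representative of the smooth type of $\Lambda_1$ is decomposably slice.

### The idea

Algebraically, a pinch sets a closed element of degree zero equal to $1$. A decomposable filling therefore isolates one augmentation by successively testing closed elements. We build a knot whose augmentations cannot be separated in this way.

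To do so, we tie a slice knot into two overlapping pairs of strands. On suitable two-dimensional representations, monodromy in one knotted band erases information stored in the other, and conversely.

Two ingredients come from [Ca]: the view of a saddle as an invertibility condition, and the fact that a nonzero short Reeb chord on a 2-copy makes it forget the underlying augmentation. Lemma 4.1 is a local dg version of the correspondence between satellites and representations of Ng and Rutherford [NR]. Lemma 4.2 is an algebraic relative of the construction in [CNS] of a ruling of a twisted 2-copy from two distinct rulings.

## 2. Fronts and their algebras

### 2.1. Front words

Number strands from the top and read fronts from left to right. The letters $l_i,\sigma_i,r_i$ denote a left cusp, a crossing and a right cusp at positions $i,i+1$. We use the Reidemeister moves
$$l_i\sigma_{i+1}r_i=\emptyset=l_{i+1}\sigma_ir_{i+1},\tag{R1}$$
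$$l_i\sigma_{i+1}\sigma_i=l_{i+1},\qquad l_{i+1}\sigma_i\sigma_{i+1}=l_i.\tag{R2}$$

A front is *graded* if it carries a $\mathbb Z$-valued Maslov potential $\mu$, which is one larger on the upper branch of each cusp than on the lower branch. A decomposable cobordism is *graded* if all its fronts carry potentials compatible with the moves. This is the condition that its Maslov class vanishes.

**Lemma 2.1.** *A decomposable disk can be graded. So can a decomposable concordance starting at a graded knot.*

*Proof.* By Euler characteristic, a disk has one more birth than saddles, and a concordance has equally many. The final surface is connected, so each saddle joins two different components of the surface below it. Proceed upwards. Before each saddle, add a constant to the potential on one of these two components so that the two cusps match. ∎

### 2.2. Differential graded algebras

All dgas are unital, $\mathbb Z$-graded and defined over $\mathbb F$, with $|d|=-1$. A dga is *triangular* if it is free on $x_1,\dots,x_m$ with $dx_i\in\mathbb F\langle x_1,\dots,x_{i-1}\rangle$.

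A *homotopy* between dga maps $f,f':\mathcal A\to R$ is a linear map $h$ of degree $1$ with
$$h(xy)=h(x)f'(y)+f(x)h(y),\qquad f+f'=dh+hd.$$
Equivalently, $(f,h,f')$ is a dga map to the path algebra $R^I$. This consists of triples with
$$(a,b,c)(a',b',c')=(aa',\,ab'+bc',\,cc'),\qquad d(a,b,c)=(da,\,a+c+db,\,dc).$$
The *constant paths* $(a,0,a)$ form a copy of $R$.

We use two standard facts about a triangular dga $\mathcal A$.

* **(H1)** Homotopy of maps out of $\mathcal A$ is an equivalence relation compatible with composition. Given $f$, any values of $h$ of the correct degrees on the generators determine a unique dga map $f'$ homotopic to $f$ by $h$. (See [FHT, §26] and [Ka].)
* **(H2)** If $dx_i=x_j+w$ with $w\in\mathbb F\langle x_1,\dots,x_{j-1}\rangle$, then $\mathcal A/(x_i,dx_i)$ is triangular and the quotient map is a homotopy equivalence. (See [RS, I, Theorem 2.1] and [PR, §2.1].)

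An *augmentation* is a dga map to $\mathbb F$, concentrated in degree zero.

### 2.3. The cellular dga

Given a graded front or tangle, choose finitely many $x$-values, called *vertices*. They must include all crossings and cusps, with at most one at each vertex, and the two ends of a tangle. The intervals between consecutive vertices are *edges*. A cusp point does not count as a strand over its vertex.

Matrices are indexed by strands, and triangularity refers to the top-to-bottom order. Matrix units are written $E_{ij}$. A matrix $M$ over a dga $R$ has *degree $m$* if $M_{ij}\in R_{m+\mu(i)-\mu(j)}$. Put
$$N=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\text{so that}\qquad NN^t+N^tN=1.$$

An **$R$-system** consists of the following data.

* For each vertex $v$, a strictly upper triangular matrix $A_v$ of degree $-1$ with $dA_v=A_v^2$. At a crossing, both entries between the two crossing strands vanish.
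* For each edge $e$, an upper unitriangular matrix $U_e$ of degree $0$ with
$$dU_e=A_e^-U_e+U_eA_e^+.$$

Here $A_e^-$ and $A_e^+$ are the matrices $A_v$ at the left and right ends of $e$. If two strands over $e$ meet in a cusp at $v$, we use $A_v\oplus N$ instead, with $N$ on those two strands.

Taking all permitted off-diagonal entries as free generators defines a triangular dga $\mathcal A(\Lambda)$. The $R$-systems are exactly the dga maps $\mathcal A(\Lambda)\to R$. For $R=\mathbb F$ they are essentially the Morse complex sequences of Pushkar and Henry [He].

This is the cellular dga of Rutherford and Sullivan. We use the following known theorem; see [RS] and, for links in $\mathbb R^3$, [PR, §4].

**Invariance.** *For a graded link, $\mathcal A(\Lambda)$ is stable tame isomorphic to the Chekanov–Eliashberg dga over $\mathbb F$. Hence, by [Che], its homotopy type is independent of the vertices and invariant under graded Legendrian isotopy.*

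**Lemma 2.2.** *If $\Lambda_-$ is obtained from $\Lambda_+$ by a graded pinch, then $\mathcal A(\Lambda_-)$ is homotopy equivalent to $\mathcal A(\Lambda_+)/(a+1)$ for a closed generator $a$ of degree zero.*

*Proof.* Put a nonsingular vertex, with matrix $(a_{ij})$, where strands $k,k+1$ of $\Lambda_+$ are to be pinched. Then $a=a_{k,k+1}$ is closed of degree zero. After setting $a=1$,
$$da_{i,k+1}=a_{ik}+\sum_{i<m<k}a_{im}a_{m,k+1},\qquad da_{kj}=a_{k+1,j}+\sum_{k+1<m<j}a_{km}a_{mj}.$$
Apply (H2) for $i=k-1,k-2,\dots$ and then for $j=k+2,k+3,\dots$. At each step the sum has already been killed. The vertex matrix becomes $\bar A\oplus N$, where $\bar A$ is the matrix of generators on the other strands.

In $\mathcal A(\Lambda_-)$, let $e$ be the edge between the two new cusps. Cancel $(U_e)_{ij}$ against $(A_e^+)_{ij}$ in order of increasing $j-i$. This sets $U_e=1$ and $A_e^+=A_e^-$, and produces the same dga. ∎

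For a homotopy $h$ between augmentations $(A,U)$ and $(A',U')$, put $g_v=1+h(A_v)$ and $H_e=h(U_e)$. The homotopy equations read
$$A_vg_v=g_vA'_v,\qquad g_e^-U'_e+U_eg_e^+=A_e^-H_e+H_eA_e'^+.\tag{1}$$
Here $g_e^\pm$ is $g_v$ at the corresponding end, extended by the identity on cusp strands. By (H1), the permitted entries of $g_v$ and $H_e$ can be prescribed freely.

**Lemma 2.3 (sweeping).** *Let $(A,U)$ be an augmentation, and let $e$ be an edge with right end $v$. Let $(\tilde U,\tilde A)$ be another solution over $\mathbb F$ of the conditions at $e$ and $v$, with the same $A_e^-$. Put $Z=U_e^{-1}\tilde U$. If $v$ is a crossing, assume that the entry of $Z$ between the crossing strands is zero.*

*Then a homotopy replaces $(U_e,A_v)$ by $(\tilde U,\tilde A)$. Its only other effect is to multiply the next edge matrix on the left by $g^{-1}$, where $g$ is the submatrix of $Z$ on the strands over $v$, extended by the identity if necessary.*

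*Proof.* We have $A_e^+Z=Z\tilde A^+$. If $v$ is not a right cusp, take $g_v=Z$, with all other $g$'s equal to $1$ and all $H$'s zero.

If $v$ is a right cusp, write $Z$ in blocks, with index $1$ for the cusp strands and $0$ for the rest. For degree reasons $Z_{11}=1$. Also
$$A_vZ_{00}=Z_{00}\tilde A,\qquad A_vZ_{01}=Z_{01}N,\qquad NZ_{10}=Z_{10}\tilde A.$$
Hence (1) holds with
$$g_v=Z_{00},\qquad H_e=U_e\begin{pmatrix}0&Z_{01}N^t\\N^tZ_{10}&0\end{pmatrix}.$$
This $H_e$ is strictly upper triangular because the cusp strands are adjacent. ∎

## 3. The obstruction

For an integer $j$ with $|j|\ge2$, let $M_j$ be the algebra of $2\times2$ matrices over $\mathbb F$, with zero differential and
$$|e_{00}|=|e_{11}|=0,\qquad|e_{01}|=j,\qquad|e_{10}|=-j.$$
Let $B_j\subset M_j$ be the upper triangular subalgebra. Its diagonal entries give dga maps $\pi_0,\pi_1:B_j\to\mathbb F$.

**Definition.** A *bridge* is a pair of dga maps $\rho,\rho':\mathcal A\to B_j$, for some $|j|\ge 2$, that are homotopic as maps to $M_j$. Its *corners* are the four augmentations $\pi_i\rho$ and $\pi_i\rho'$. It *joins* the class $[\pi_i\rho]$ to $[\pi_i\rho']$, for $i=0$ and for $i=1$.

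A set $T\subset\operatorname{Aug}(\mathcal A)$ is *inseparable* if any two of its elements are connected by a chain of bridges, each having all four corners in $T$.

The *cohesion* $\kappa(\mathcal A)$ is the largest $m$ such that every class lies in an inseparable set with at least $m$ elements. It is $\infty$ if there are no augmentations. Put $\kappa(\Lambda)=\kappa(\mathcal A(\Lambda))$.

Thus $\kappa(\Lambda)\le|\operatorname{Aug}(\Lambda)|$ whenever $\Lambda$ has an augmentation. Since $\mathcal A(\emptyset)=\mathbb F$, we have $\kappa(\emptyset)=1$.

**Theorem 3.1.** *If there is a graded decomposable cobordism from $\Lambda_-$ to $\Lambda_+$, then $\kappa(\Lambda_-)\ge\kappa(\Lambda_+)$.*

*Proof.* We check the three elementary cobordisms.

*Isotopy.* Precomposition with a dga map takes bridges to bridges and corners to corners. A homotopy equivalence induces a bijection on $\operatorname{Aug}$. So $\kappa$ depends only on the homotopy type.

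*Birth.* Move the new unknot far to the right. Then $\mathcal A(\Lambda_+)$ is obtained from $\mathcal A(\Lambda_-)$ by freely adjoining one closed generator of degree $1$. Restriction is a bijection on $\operatorname{Aug}$ and takes bridges to bridges. The inequality follows.

*Saddle.* By Lemma 2.2, we must compare $\mathcal A$ with $\bar{\mathcal A}=\mathcal A/(a+1)$, where $da=0$ and $|a|=0$.

Let $R$ be $\mathbb F$ or $M_j$, and let $h$ be a homotopy between $f,f':\mathcal A\to R$. Then $f(a)=f'(a)$, because $da=0$ and $R$ has zero differential. Also $h(a)=0$, because $R$ vanishes in degree $1$. If $f(a)=1$, the derivation rule shows that $h$ kills the ideal $(a+1)$. In that case the homotopy descends to $\bar{\mathcal A}$.

Taking $R=\mathbb F$ identifies $\operatorname{Aug}(\bar{\mathcal A})$ with the set of classes in $\operatorname{Aug}(\mathcal A)$ that send $a$ to $1$. Let $T\subset\operatorname{Aug}(\mathcal A)$ be an inseparable set containing such a class. Taking $R=M_j$ shows that classes joined by a bridge agree on $a$. Hence $T\subset\operatorname{Aug}(\bar{\mathcal A})$.

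Now consider a bridge with all corners in $T$. Elements of $M_j$ of degree zero are diagonal, so $\rho(a)=\rho'(a)=1$. The bridge therefore descends to $\bar{\mathcal A}$, and $T$ is inseparable for $\bar{\mathcal A}$. Thus $\kappa(\bar{\mathcal A})\ge\kappa(\mathcal A)$. ∎

## 4. Long knots and their 2-copies

A *long knot* $K$ is a connected graded tangle with one strand at each end, both of potential $0$. Its *2-copy* consists of $K$ and a small vertical translate of $K$.

We can tie the 2-copy into adjacent strands $i,i+1$ of any front. The resulting word $K_i^{(2)}$ is obtained from the word of $K$ by the substitutions
$$l_k\mapsto l_ml_{m+2}\sigma_{m+1},\qquad\sigma_k\mapsto\sigma_{m+1}\sigma_m\sigma_{m+2}\sigma_{m+1},\qquad r_k\mapsto\sigma_{m+1}r_{m+2}r_m,$$
where $m=i+2k-2$. We call this tangle, including the other strands above and below it, a *box*. The potential on each copy is that of $K$ plus that of the strand it replaces.

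Each edge of $K$ gives a *main edge* of the box. The remaining, *auxiliary*, edges lie inside the doubled crossings and cusps.

### 4.1. Systems on a box

We first define three elements $P,Q,S\in\mathcal A(K)$. Moving from left to right, we construct a row $\lambda$, a column $\nu$ and an element $\tau$ over $\mathcal A(K)$ satisfying
$$d\lambda=\lambda A,\qquad d\nu=A\nu,\qquad d\tau=1+\lambda\nu,\tag{2}$$
where $A$ is the current matrix $A_v$ or $A_e^\pm$.

* Start with $(\lambda,\nu,\tau)=(1,1,0)$.
* At a left cusp, extend $\lambda$ and $\nu$ by zeros.
* Along an edge, pass to $(\lambda U_e,\ U_e^{-1}\nu,\ \tau)$.
* At a right cusp, let $\lambda_1,\nu_1$ be the parts on the cusp strands and $\lambda_0,\nu_0$ the remaining parts. Pass to $(\lambda_0,\ \nu_0,\ \tau+\lambda_1N^t\nu_1)$.

Each step preserves (2). For the last one, use
$$d(\lambda_1N^t\nu_1)=\lambda_1(NN^t+N^tN)\nu_1=\lambda_1\nu_1.$$

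Let $(P,Q,S)$ be the final value. Then $P$ and $Q$ are closed of degree $0$, while $|S|=1$ and $dS=1+PQ$. Consequently every augmentation $G$ of $K$ satisfies
$$G(P)=G(Q)=1,\qquad G(S)=0.\tag{3}$$

Now let $R$ be a dga. Let $X$ be a possible vertex matrix at the left end of a box, so that $dX=X^2$. Separate the two strands being tied from those above and below:
$$X=\begin{pmatrix}X_t&\alpha&\gamma\\0&Y&\beta\\0&0&X_b\end{pmatrix},\qquad Y=yE_{12}.$$
Then $dY=Y^2=0$. Let $R_Y$ be the dga of $2\times2$ matrices over $R$ indexed by these two strands. It is graded as in §2.3 and has differential $d+[Y,\cdot]$.

**Lemma 4.1.** *A dga map $\varphi:\mathcal A(K)\to R_Y$ determines an $R$-system on the box with left end $X$ and right end*
$$\begin{pmatrix}X_t&\alpha\varphi(P)&\gamma+\alpha\varphi(S)\beta\\0&Y&\varphi(Q)\beta\\0&0&X_b\end{pmatrix}.$$
*The construction commutes with dga maps $R\to R'$.*

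*If $R=\mathbb F$, $y=0$ and $\varphi=\operatorname{diag}(G,G')$, then the diagonal block on the 2-copy is $G\oplus G'$, with identity matrices on the auxiliary edges.*

*Proof.* Apply $\varphi$ entrywise, and put $\Delta=\operatorname{diag}(X_t,Y,\dots,Y,X_b)$. Wherever $K$ carries the data $(A,\lambda,\nu,\tau)$, use the matrix $\Delta+\Theta$, where
$$\Theta=\begin{pmatrix}0&\alpha\varphi(\lambda)&\gamma+\alpha\varphi(\tau)\beta\\0&\varphi(A)&\varphi(\nu)\beta\\0&0&0\end{pmatrix}.$$
With $\delta=d+[\Delta,\cdot]$, the equations of a system become
$$\delta\Theta=\Theta^2,\qquad\delta U=\Theta^-U+U\Theta^+.$$
We have $\delta\alpha=\delta\beta=0$, $\delta\gamma=\alpha\beta$ and $\delta\varphi=\varphi d$. So (2) gives $\delta\Theta=\Theta^2$.

*Main edges.* The matrix $\operatorname{diag}(1,\varphi(U_e),1)$ solves the edge equation. If $e$ ends in a right cusp, multiply it on the right by the unitriangular matrix $Z$ whose only off-diagonal blocks are
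$$Z_{\rm top,cusp}=\alpha\varphi(\lambda_1N^t),\qquad Z_{\rm cusp,bottom}=\varphi(N^t\nu_1)\beta.$$
Then $\delta Z=\Theta Z+Z(\Theta_v\oplus\varphi(N))$, where $\Theta$ and $\Theta_v$ use the data before and after the cusp step. In the two displayed blocks this identity is $NN^t+N^tN=1$. In the top–bottom block it is the rule for updating $\tau$. In the other blocks it is immediate.

*Doubled crossings.* All entries between the two crossing bands vanish. Use the same matrix at all four crossings, and identity matrices on the edges between them.

*Doubled cusps.* The four cusp strands carry the direct summand $\left(\begin{smallmatrix}Y&1\\0&Y\end{smallmatrix}\right)$. Let $p_a,q_a$ be the upper and lower branches of copy $a$. Next to the two cusps the order is $p_1,q_1,p_2,q_2$, and the required summand is $N\oplus N$.

On the edge between these cusps and the crossing of $q_1$ with $p_2$, use $1+yE_{q_1p_2}$. This matrix is closed and is its own inverse. It conjugates $N\oplus N$ to
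$$N\oplus N+yE_{p_1p_2}+yE_{q_1q_2},$$
which is the given summand and is permitted at the crossing. Use the identity on the edge between the two cusps.

The remaining assertions follow from these formulas. ∎

### 4.2. Producing monodromy

Two augmentations $G,G'$ of $K$ have the *same type* if, for every edge $e$, the matrices $G(A_e^-)$ and $G'(A_e^-)$ are conjugate by an upper unitriangular matrix of degree zero. We write $G\not\sim G'$ if their types differ.

**Lemma 4.2.** *If $G\not\sim G'$, there is a dga map*
$$\chi=\begin{pmatrix}G&0\\D&G'\end{pmatrix}:\mathcal A(K)\to\operatorname{Mat}_2(\mathbb F),$$
*with target concentrated in degree zero, such that $\chi(P)=\chi(Q)=1+E_{21}$ and $\chi(S)=0$.*

*Proof.* Choose $e$ so that $X=G(A_e^-)$ and $X'=G'(A_e^-)$ are not conjugate. We claim that there is a matrix $\eta$ of degree $1$ such that
$$\psi=X'\eta+\eta X$$
is upper triangular and has trace $1$.

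Suppose not. Then the trace on upper triangular matrices of degree zero extends to a functional on all matrices of degree zero that kills every $X'\eta+\eta X$. Write this functional as $\operatorname{tr}(g\,\cdot)$, with $g$ of degree zero. Since it agrees with the trace on upper triangular matrices, $g$ is upper unitriangular. Since $\operatorname{tr}((gX'+Xg)\eta)=0$ for all $\eta$, we get $gX'=Xg$. This contradiction proves the claim.

Start with the system $\operatorname{diag}(G,G')$, and multiply its matrix on $e$ on the left by $1+\psi\otimes E_{21}$. The equations still hold, because $X'\psi=\psi X$. The only defect is that this edge matrix now has diagonal entries $1+\psi_{ii}E_{21}$.

By construction, $P$ is the ordered product of the edge matrices, with inclusions and projections inserted at cusps. Write $P=\lambda\zeta$, splitting this product just before $U_e$. Then $G'(\lambda)X'=0$ and $XG(\zeta)=0$, so $G'(\lambda)\psi G(\zeta)=0$. Hence, by (3), the product for the modified matrices is still $1$.

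It remains to repair the diagonal. Define an $\mathbb F$-valued function $c$ along the arc $K$. It starts at $0$ and jumps by $\psi_{ii}$ at the midpoint of strand $i$ over $e$. Its final value is $\operatorname{tr}\psi=1$.

At each vertex, conjugate by the diagonal matrix $C$ with entries $1+cE_{21}$, and replace each edge matrix $U$ by $C^-UC^+$. The blocks $N$ are preserved, because $c$ agrees on the two branches of each cusp. All edge matrices are now unitriangular, so they define a dga map $\chi$ of the required form.

The factors $C$ telescope, giving $\chi(P)=1+E_{21}$. Finally, $\chi(S)=0$ by degree, so $\chi(Q)=\chi(P)^{-1}=1+E_{21}$. ∎

### 4.3. A slice long knot

Let
$$K_1=l_2l_4\ \sigma_1\sigma_3\,\sigma_2^2\,\sigma_1\sigma_3\,\sigma_2^2\,\sigma_1\sigma_3\ r_4r_2,$$
and let $K_n$ be the concatenation of $n$ copies of $K_1$. The front $K_1$ is a long version of the usual $m(9_{46})$, although we do not use this fact. After $l_2l_4$, the potentials are $0,0,-1,-1,-2$. So all potentials on $K_n$ lie in $\{0,-1,-2\}$.

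**Lemma 4.3.** *$K_n$ has augmentations of at least $2^n$ types.*

*Proof.* Augmentations of long knots concatenate, so it suffices to treat $K_1$. In this proof we index matrices by position. Write $(ab)(cd)$ for $E_{ab}+E_{cd}$. We must start and finish the braid part with $(23)(45)$.

At $\sigma_k$, a matrix $X$ with $X_{k,k+1}=0$ can follow the strands. This conjugates it by the transposition $\Pi$ of $k$ and $k+1$.

Suppose that the two strands have equal potentials, and that row $k$ and column $k+1$ of $X$ vanish. Then we may instead *switch*, by inserting the factor $Z=1+E_{k,k+1}$ on both sides of the crossing. Since $Z\Pi Z=1+E_{k+1,k}$ commutes with $X$, the matrix is unchanged.

The following table gives two augmentations. It lists the matrix after each group of letters.

| Switches | $\sigma_1\sigma_3$ | $\sigma_2^2$ | $\sigma_1\sigma_3$ | $\sigma_2^2$ | $\sigma_1\sigma_3$ |
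|---|---|---|---|---|---|
| first $\sigma_1$, last $\sigma_3$ | (24)(35) | (24)(35) | (13)(45) | (13)(45) | (23)(45) |
| first $\sigma_3$, last $\sigma_1$ | (13)(45) | (13)(45) | (24)(35) | (24)(35) | (23)(45) |

After the very first crossing, the two matrices are $(23)(45)$ and $(13)(45)$. Their $(2,3)$ entries differ, and unitriangular conjugation preserves this entry. So the types differ. ∎

**Lemma 4.4.** *If $\Lambda'$ is obtained by tying $K_n^{(2)}$ into two adjacent strands of $\Lambda$, there is an exact Lagrangian concordance from $\Lambda$ to $\Lambda'$.*

*Proof.* Write $K_1=l_2\sigma_1l_4\cdots$ and pinch by inserting $r_2l_2$ after $l_2\sigma_1$. By (R1) and the planar isotopy $l_2l_4=l_2l_2$, the result is
$$l_2\ l_2(\sigma_3\sigma_2)(\sigma_2\sigma_3)(\sigma_1\sigma_2)(\sigma_2\sigma_1)\ \sigma_3r_4r_2.$$
Four applications of (R2) absorb the parentheses, changing the second cusp successively to $l_3,l_2,l_1,l_2$. What remains is $l_2l_4\sigma_3r_4r_2=l_2r_2$. This is a trivial strand together with a split standard unknot.

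Thus births, compactly supported isotopies and saddles give an embedded Lagrangian plane $C\subset\mathbb R_t\times\mathbb R^3$. It is the cylinder over the $x$-axis for $t\ll0$ and for $|x|\gg0$, and it is the cylinder over $K_n$ for $t\gg0$.

The nontrivial part of $C$ is a rectangle with these product collars. So $C$ carries a function without critical points that equals $e^t$ outside a compact set. Extend it to a Hamiltonian on the symplectization that equals $e^t$ outside a compact set.

The Hamiltonian vector field is nowhere tangent to $C$, since $C$ is Lagrangian and the function has no critical points on $C$. Outside a compact set it generates translation in $z$. Hence, for small $\theta>0$, the time-$\theta$ image $C_\theta$ is disjoint from $C$. The union $C\cup C_\theta$ is a concordance from two parallel lines to $K_n^{(2)}$. It is trivial for $|x|\gg0$ and bounded in $y$ and $z$.

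For $a,b>0$, the maps $(t,x,y,z)\mapsto(t-\log ab,\ ax,\ by,\ abz)$ preserve $e^t(dz-y\,dx)$. They shrink the nontrivial part of this concordance into the cylinder over an arbitrarily small region. Isotope the two strands of $\Lambda$ to be horizontal and sufficiently close over a short interval, and insert the shrunken concordance into $\mathbb R\times\Lambda$.

The result is an embedded Lagrangian concordance. It is exact, because on each inserted plane the Liouville form has a compactly supported primitive. ∎

## 5. Two boxes give large cohesion

Fix $K=K_n$. Suppose that a graded front has a left cusp $l_{i+1}$, with upper branch $p$ and lower branch $q$, immediately below a strand $s$. Assume that
$$|\mu(s)-\mu(p)|\ge4,\qquad|\mu(s)-\mu(q)|\ge4.\tag{4}$$
Use (R2) to rewrite the cusp as $l_i\sigma_{i+1}\sigma_i$. Then insert two boxes:
$$\Gamma=l_i\ \sigma_{i+1}\ K^{(2)}_i\ K^{(2)}_{i+1}\ \sigma_i.$$
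The three strands appear in the following orders, where brackets mark the pair being tied:
$$(p,q,s)\ \longrightarrow\ ([p,s],q)\ \longrightarrow\ (p,[s,q])\ \longrightarrow\ (s,p,q).$$
We include in $\Gamma$ one further edge after the last crossing, ending at a nonsingular vertex.

**Theorem 5.1.** *Every graded link $\Lambda'$ whose front contains $\Gamma$ satisfies $\kappa(\Lambda')\ge16^n$.*

### 5.1. A normal form for all augmentations

Given an augmentation, let $A_0$ be its matrix at the initial cusp of $\Gamma$, and put
$$X=A_0\oplus N=A_0+E_{pq}.$$
This matrix is permitted in all three orders of $p,q,s$, and at both crossings.

Let $\mathbf G=(G_1,G_2,G_3,G_4)$ be four augmentations of $K$, which we call *labels*. Define the *standard system* on $\Gamma$ as follows.

* Outside the boxes, use $X$ at all vertices after the cusp, and identity matrices on the edges.
* In the first box, apply Lemma 4.1 to $\operatorname{diag}(G_1,G_2)$.
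* In the second box, apply Lemma 4.1 to $\operatorname{diag}(G_3,G_4)$.

By (3), each box has $X$ at both ends. So the labels can be changed without changing anything outside the boxes.

**Lemma 5.2.** *Every augmentation of $\Lambda'$ is homotopic to one that is standard on $\Gamma$.*

*Proof.* Work from left to right using Lemma 2.3. At the two crossings outside the boxes, the strands have different potentials, so the hypothesis of that lemma is automatic.

Suppose the augmentation is standard up to the left end of a box. The strands of the 2-copy are consecutive, so the diagonal blocks on them form a system on $K^{(2)}$. By (4), any two potentials on different copies differ by at least $2$. All entries between different copies therefore vanish for degree reasons. The block system is thus the direct sum of two systems on $K$, each with some extra nonsingular vertices.

For each copy, apply homotopies (1) with $H=0$ and with $g_v$ supported on that copy at its extra vertices. These move all of its edge matrices onto the main edges. They change nothing outside the box. The block on the 2-copy now agrees with that of a standard system, for some pair of labels.

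Now sweep through the box towards this standard system. At each step, the matrix $Z$ of Lemma 2.3 has identity block on the 2-copy. So the hypothesis at crossings holds, and the homotopy does not change that block on the next edge. ∎

Fix an augmentation that is standard on $\Gamma$. Let $\varepsilon_{\mathbf G}$ be obtained from it by changing the labels to $\mathbf G$, and put
$$T=\{[\varepsilon_{\mathbf G}]:\ \mathbf G\text{ arbitrary}\}.$$

Suppose that $\varepsilon_{\mathbf G}$ and $\varepsilon_{\mathbf G'}$ are homotopic. The conjugating matrices in (1) restrict to each 2-copy, and they split between its two copies by degree. Hence $G_k$ and $G'_k$ have the same type for every $k$. By Lemma 4.3,
$$|T|\ge(2^n)^4=16^n.$$
By Lemma 5.2, every class lies in such a set $T$. To prove Theorem 5.1, it remains to show that $T$ is inseparable.

### 5.2. Two ways to fill a box over $B_j$

Write $\xi=e_{01}\in B_j$. In either box, call the upper tied strand $1$ and the lower one $2$. Given augmentations $F_a^i$ of $K$, for $a\in\{1,2\}$ and $i\in\{0,1\}$, put
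$$\varphi_0=\sum_{a,i}F_a^i\;e_{ii}E_{aa}.$$
Let $\hat X$ be the incoming matrix over $B_j$, with entry $y$ between the two tied strands.

**Twisting box.** *Suppose that $y=0$, that $\xi E_{21}$ has degree zero, and that $F_2^0\not\sim F_1^1$. Then there is a $B_j$-system on the box from $\hat X$ to $Z\hat XZ$, where $Z=1+\xi E_{21}$.*

Apply Lemma 4.2 with $G=F_1^1$ and $G'=F_2^0$. Then $\varphi=\varphi_0+D\,\xi E_{21}$ is a dga map, with $\varphi(P)=\varphi(Q)=Z$ and $\varphi(S)=0$. Lemma 4.1 gives the system. Note that $Z$ is *lower* triangular, so it could not be used as an ordinary edge matrix.

**Forgetting box.** *Suppose that $y=\xi$ and $F_1^0=F_2^1=F$. Then there is a $B_j$-system on the box from $\hat X$ to $\hat X$. Replacing this pair of labels by any other common value $F'$ changes the system by a homotopy over $M_j$ that is constant at both ends of the box.*

Here $\varphi_0$ commutes with $Y=e_{01}E_{12}$, so it is a dga map to $(B_j)_Y$. Lemma 4.1 and (3) give the system.

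Let $\varphi_0'$ be the corresponding map for $F'$. Put $Y^*=e_{10}E_{21}$, which has degree $1$, and
$$h=(F+F')\,Y^*.$$
Then $h(uv)=h(u)\varphi_0'(v)+\varphi_0(u)h(v)$ and $hd=0$. Moreover,
$$[Y,h]=(F+F')(e_{00}E_{11}+e_{11}E_{22})=\varphi_0+\varphi_0'.$$
So $(\varphi_0,h,\varphi_0')$ is a dga map to $((M_j)_Y)^I=(M_j^I)_Y$. By (3), it sends $P,Q,S$ to the constant paths $1,1,0$. Apply Lemma 4.1 over $R=M_j^I$, with the constant path $\hat X$ as input. The result is the required homotopy.

In both kinds of box, $\pi_i\varphi=\operatorname{diag}(F_1^i,F_2^i)$. If $\pi_i\hat X=X$, naturality in Lemma 4.1 shows that $\pi_i$ of the system is standard, with labels $F_1^i,F_2^i$.

### 5.3. The bridges

Take two tuples of labels $\mathbf G^0$ and $\mathbf G^1$. We construct $B_j$-systems $\rho$ on $\Lambda'$ with $\pi_i\rho=\varepsilon_{\mathbf G^i}$. Outside $\Gamma$, use the fixed augmentation, regarded as scalar. Inside $\Gamma$, edges not mentioned below carry the identity.

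**First bridge.** Let $j=\mu(q)-\mu(s)$, so that $|j|\ge4$. Assume
$$G_1^0=G_2^1,\qquad G_4^0\not\sim G_3^1.\tag{5}$$
Before the first crossing, the order is $(p,q,s)$. On that edge use $Z=1+\xi E_{qs}$, which is upper triangular there. It changes $X$ to
$$ZXZ=X+\xi E_{ps}+\xi E_{qs}X.$$
Row $s$ of $X$ involves only strands below $p,q,s$. So this matrix is permitted at the crossing of $q$ with $s$. Its $(p,s)$ entry is $\xi$ and its $(s,q)$ entry is $0$.

By (5), the first box can be filled as a forgetting box and the second as a twisting box. The second box conjugates by the same matrix $Z$, which restores $X$. Continue with $X$ to the end of $\Gamma$.

The homotopy in the forgetting box extends by constant paths over the rest of the front. We obtain a bridge that replaces $G_1^0=G_2^1$ by any other common value and keeps the other six labels.

**Second bridge.** Let $j=\mu(s)-\mu(p)$, so again $|j|\ge4$. Assume
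$$G_2^0\not\sim G_1^1,\qquad G_3^0=G_4^1.\tag{6}$$
Keep $X$ up to the first box, and fill that box as a twisting box. With $Z=1+\xi E_{sp}$, its output is
$$ZXZ=X+\xi E_{sq}+\xi XE_{sp}.$$
The $(s,q)$ entry is now $\xi$, so the second box can be filled as a forgetting box.

Column $s$ of $X$ involves only strands above $p,q,s$. So the matrix is permitted at the crossing of $p$ with $s$. After that crossing the order is $(s,p,q)$, in which $Z$ is upper triangular. Use $Z$ on the last edge to restore $X$.

As before, we obtain a bridge. It replaces $G_3^0=G_4^1$ by any other common value and keeps the other six labels.

*End of the proof of Theorem 5.1.* All corners of these bridges lie in $T$. Since $K$ has at least two types, either one of $\mathbf G^0,\mathbf G^1$ may be prescribed arbitrarily, and the other can then be chosen to satisfy (5). The same holds for (6).

Let $\mathbf G$ be any tuple. Taking $\mathbf G^0=\mathbf G$, the first bridge changes its first label arbitrarily, and the second bridge changes its third label arbitrarily. Taking $\mathbf G^1=\mathbf G$, the two bridges change its second and fourth labels. In each case the other three labels of $\mathbf G$ stay fixed.

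Hence any two elements of $T$ are connected by bridges with all corners in $T$. So $T$ is inseparable, and $\kappa(\Lambda')\ge16^n$. ∎

## 6. Proofs of the main results

By six applications of (R1), the front
$$l_1\,l_2^{\,6}\,(\sigma_3r_2)^6\,r_1$$
is the standard unknot. Give its top strand $s$ potential $1$. The branches of the $k$-th cusp $l_2$ then have potentials $k$ and $k-1$. The sixth such cusp lies immediately below $s$ and satisfies (4). Replacing it by $\Gamma$ defines
$$\boxed{\ \Lambda_n=l_1\,l_2^{\,5}\ \ l_1\sigma_2\,(K_n)^{(2)}_1\,(K_n)^{(2)}_2\,\sigma_1\ \ (\sigma_3r_2)^6\,r_1.\ }$$

A front of $\Lambda_n\#\Lambda$ is obtained by deleting the last letter of this word and the first letter of a compatibly oriented front of $\Lambda$, and concatenating. Removing the two boxes from this front leaves a front of $\Lambda$.

**Proof of Theorem B.** Two applications of Lemma 4.4 give an exact concordance from $\Lambda$ to $\Lambda_n\#\Lambda$.

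The front of $\Lambda_n\#\Lambda$ contains $\Gamma$, and its Maslov potential is unique up to a constant. Given a graded decomposable cobordism from $\Lambda_-$, Theorems 3.1 and 5.1 yield
$$\kappa(\Lambda_-)\ge\kappa(\Lambda_n\#\Lambda)\ge16^n.$$
If $\Lambda_-$ has an augmentation, it follows that $|\operatorname{Aug}(\Lambda_-)|\ge16^n$. ∎

**Proof of Theorem A.** Apply Theorem B to the standard unknot, and attach its standard Lagrangian disk to the concordance. This gives an exact Lagrangian disk bounded by $\Lambda_1$.

Suppose that $\Lambda_1\#\Lambda$ bounds a decomposable disk. By Lemma 2.1 the disk is graded, and in particular $\Lambda$ has rotation number zero. Since $|\operatorname{Aug}(\emptyset)|=1<16$, this contradicts Theorem B.

Finally, a decomposable filling of a knot is connected, since it has no closed components. An orientable Lagrangian filling of genus $g$ satisfies $\mathrm{tb}=2g-1$ [Cha]. As $\Lambda_1$ bounds a Lagrangian disk, any orientable decomposable filling of $\Lambda_1$ would be a disk. We have just excluded this. ∎

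**Proof of Corollary C.** For (1), let $\Lambda$ be the maximal-tb $(2,2g+1)$ torus knot. It has an exact filling of genus $g$ and Maslov class zero [EHK]. Attaching the concordance gives such a filling of $\Lambda_1\#\Lambda$. Theorem B with $\Lambda_-=\emptyset$ excludes a decomposable one.

For (2), choose $n$ with $16^n>|\operatorname{Aug}(\Lambda)|$ and put $\Lambda'=\Lambda_n\#\Lambda$. A decomposable concordance from $\Lambda$ to $\Lambda'$ would be graded by Lemma 2.1, contradicting Theorem B. ∎
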